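\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ver}{\mathrm{Ver}}
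\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Thick ideals of the Brauer category]{Thick ideals of the Brauer category
and positivity of tilting characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The prime thick tensor ideals of the Brauer category are classified in every
characteristic $p>0$. The non-zero ones are the kernels of the functors defined
by semisimple objects with a bilinear form in the higher Verlinde category
$\Ver_{p^\infty}$, and every non-zero proper thick ideal is a finite
intersection of them. We also classify the prime thick ideals of tilting modules
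for $\GL_m$, for all $m$ and $p$, and prove Coulembier's conjecture that the
T-indecomposable inductive systems of the symmetric groups correspond to the
semisimple objects of $\Ver_{p^\infty}$. It follows that the Grothendieck ring
of every symmetric tensor category of moderate growth has a canonical positive
homomorphism to that of $\Ver_{p^\infty}$, as the Benson--Etingof--Ostrik
conjecture predicts. In particular the growth dimension is additive and
multiplicative, and its values are cyclotomic integers. All of this is deduced
from a determination of the complex diagonal matrices at which every modular
tilting character of $\GL_m$ is non-negative.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The second fundamental theorem of invariant theory describes the relations among
the invariants of a classical group. Lehrer and Zhang \cite{LZ} expressed it as a
statement about one functor. They presented the Brauer category $\cB(\delta)$ by
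generators and relations, so that a space with a non-degenerate symmetric or skew
form defines a tensor functor on $\cB(\delta)$, and they found the kernel of this
functor. Their presentation applies equally to an object with a form in any
symmetric monoidal category. One may therefore ask which kernels occur at all. In
characteristic zero the answer is that every non-zero proper tensor ideal comes
from an orthosymplectic supergroup. This was proved for ideals of objects, or
\emph{thick} ideals, by Comes and Heidersdorf \cite{CH}, and for ideals of
morphisms by Coulembier \cite{C1}.

In characteristic $p>0$ there are further examples, coming from the categories
$\Ver_p\subset\Ver_{p^2}\subset\dots\subset\Ver_{p^\infty}$ of \cite{BEO,C2}.
The classification of thick ideals has been open even for the symmetric groups,
where it is essentially Zalesskii's problem of describing inductive systems of
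simple modules. Baranov and Kleshchev \cite{BK} found the minimal inductive
systems for $p>2$, and Coulembier \cite{C3} did so for $p=2$. Coulembier has
conjectured that the T-indecomposable systems, which correspond to prime ideals,
are parametrised by the semisimple objects of $\Ver_{p^\infty}$ (see the
introduction to \cite{C3}), and has proved this for systems of partitions with at
most three rows. The problem is closely tied to that of thick ideals of tilting
modules. For quantum groups these were found by Ostrik \cite{O}. For reductive
groups there are results of Andersen \cite{A} and a conjectural description by
Achar, Hardesty and Riche \cite{AHR}, in characteristics which are large relative
to the rank. For the symmetric groups one needs $\GL_m$ with $p$ fixed and $m$
arbitrary.

In this paper we determine the prime thick ideals, in every positive
characteristic, for tilting modules of $\GL_m$ (Theorem \ref{thm:gl}), for the
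symmetric groups (Theorem \ref{thm:sym}), and for the Brauer category and its
oriented version (Theorems \ref{thm:brauer} and \ref{thm:ob}). The second of
these results is Coulembier's conjecture.

There is a consequence for arbitrary symmetric tensor categories. Benson, Etingof
and Ostrik \cite[Conjecture 1.4]{BEO} predict that every such category $\cC$ of
moderate growth has a tensor functor to $\Ver_{p^\infty}$. This is known when
$\cC$ is Frobenius exact \cite{CEO1}, and has recently been proved when $\cC$ is
finite \cite{CF,OA}. Without using these results, we construct for every $\cC$
the homomorphism of Grothendieck rings which such a functor would induce. We also
show that it computes the growth rate of the length of tensor powers
(Theorem \ref{thm:growth}).

The method is to replace ideals by inequalities. A fixed point argument shows
that a prime thick ideal of tilting modules consists of the modules whose
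character vanishes at some complex diagonal matrix $g$, at which \emph{all}
tilting characters are non-negative. For Schur functions in place of tilting
characters, such a $g$ has positive entries; this is the polynomial case of the
theorems of Aissen, Schoenberg and Whitney \cite{ASW} and Thoma \cite{Th}. The
modular analogue is Theorem \ref{thm:positive}. Although tilting characters are
very hard to compute, little needs to be known about them. The linkage principle
forces the entries of $g$ to form strings inside cosets of the $p$th roots of
unity, and we show that the $p$th powers of the centres of the strings of each
length satisfy the same inequalities again.

Several ideas have models elsewhere. The shape of the recursion is the one
predicted in \cite{AHR}. Its proof was suggested by extremal weight modules
\cite{BN} and by the decomposition numbers of RoCK blocks \cite{Tu}. The
appearance of strings resembles Rietsch's description of the totally positive
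points of the quantum cohomology of a Grassmannian \cite{R}. None of these
results is used in the proofs.

\section{The categories and their ideals}

Let $K$ be an algebraically closed field of characteristic $p>0$.

\subsection{Ideals}
All categories are $K$-linear, symmetric monoidal, additive and idempotent
complete, with finite dimensional morphism spaces and $\End(\one)=K$. We write
$K_\oplus(\cA)$ for the split Grothendieck ring of $\cA$. The category
$\cA\boxtimes\cA'$ is the additive and idempotent completion of the $K$-linear
product; its indecomposable objects are the products of indecomposable objects.

An \emph{ideal} means a thick tensor ideal: a class of objects closed under
direct sums, direct summands, and tensor products with arbitrary objects. An
ideal $I$ is \emph{prime} if $\one\notin I$, and $T\ot U\in I$ implies $T\in I$
or $U\in I$. If $\cA$ is rigid then $T$ is a summand of $T\ot T^*\ot T$. In that
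case ideals are closed under duals, and by Zorn's lemma every ideal is the
intersection of the primes containing it.

A \emph{tensor category} is a rigid abelian category $\cC$ as above whose objects
have finite length. Its zero ideal is prime. We write $\Gr(\cC)$ for its
Grothendieck ring.

\subsection{The symmetric and Brauer categories}
Let $\cS$ be the free category on one object $E$, so that
$\End(E^{\ot r})=K\Sym_r$. Its indecomposable objects $P(\la)$ are labelled by the
$p$-regular partitions, that is, those without $p$ equal non-zero parts. An
object $X$ of any category defines a functor $P\mapsto P(X)$ on $\cS$, and we
write $S_\la X$ for the image of $P(\la)$. Let $\ell(\la)$ be the number of
non-zero parts of $\la$. We use the following known fact; see
\cite[\S1.3.3]{C3} and \cite[Proposition 5.2]{BK}.

\begin{lemma}\label{lem:bounded}
A non-zero tensor ideal of morphisms in $\cS$ contains an antisymmetriser. It
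therefore contains the identity of $P(\la)$ whenever $\ell(\la)$ is sufficiently
large.
\end{lemma}

For $X$ in a tensor category put $I_X=\{P\in\cS\mid P(X)=0\}$. A filtration of $X$
induces a $\Sym_r$-stable filtration of $X^{\ot r}$, so the composition factors
of $S_\la X$, and hence $I_X$, depend only on those of $X$.

For $\delta\in\F_p$, let $\cB(\delta)$ be the additive and idempotent completion
of the category of Brauer diagrams, with generating object $V$. We take
\emph{minus} the crossing as the symmetry of $V\ot V$, as in the symplectic case
of \cite{LZ}. A \emph{skew form} on an object $X$ is a non-degenerate pairing
$X\ot X\to\one$ which the symmetry multiplies by $-1$. By
\cite[Theorem 2.6]{LZ}, an object $X$ with a skew form and $\dim X=-\delta$
defines a symmetric monoidal functor $F_X$ on $\cB(\delta)$ with $F_X(V)=X$. For
$X=K^{2n}$, the functor to $\Sp_{2n}$-modules is full \cite{DP}.

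\subsection{Tilting modules}
Let $\cT_m$ be the category of tilting modules for $\GL_m$ over $K$. Characters
identify $K_\oplus(\cT_m)$ with the ring $R_m$ of symmetric Laurent polynomials
in $m$ variables. For a dominant weight $\la\in\Z^m$, let $s_\la$ be the Weyl
character and $t_\la$ the character of the indecomposable tilting module
$T(\la)$. Then $t_\la$ is $s_\la$ plus a sum of characters $s_\mu$ with $\mu<\la$.
We write $e_a$ for the elementary symmetric functions.

The \emph{beads} of $\la$ are the integers $\la_i+m-i$. Its \emph{profile} is the
vector $(n_0,\dots,n_{p-1})$, where $n_j$ is the number of beads congruent to $j$
modulo $p$. We need the following standard facts, which hold for all $p$; see
\cite{D}, \cite[II.6, II.E]{J} and, for the last one, \cite{BrK}.

\begin{enumerate}
\item[(T1)] Tensor products, duals and restrictions to Levi subgroups of tilting
modules are tilting. Each $T(\la)$ is a summand of a tensor power of the tilting
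module $\bigwedge K^m\oplus\det^{-1}$.
\item[(T2)] Every $s_\mu$ occurring in $t_\la$ has the same profile as $\la$.
\item[(T3)] Divide the variables into an initial group $x$ and a final group $y$,
and write $\la=(\alpha,\beta)$ accordingly. The part of $t_\la(x,y)$ of highest
degree in $x$ is $t_\alpha(x)t_\beta(y)$.
\item[(T4)] If $\sigma_i-\sigma_{i+1}=p-1$ for all $i<m$, then
$t_{\sigma+p\nu}(x)=s_\sigma(x)\,t_\nu(x_1^p,\dots,x_m^p)$.
\item[(T5)] $\prod_{i,j}(1+x_iy_j)=\sum_\la t_\la(x)\ch L(\la')(y)$. Here $\la$
runs over partitions, $\la'$ is the conjugate partition, and $L(\la')$ is the
simple module.
\item[(T6)] For a $p$-regular partition $\la$, the module $S_\la(K^m)$ is $T(\la)$
if $\ell(\la)\le m$ and is zero otherwise. Its character is the specialisation of
a symmetric function independent of $m$, also written $t_\la$, which is a
polynomial in the power sums of degree prime to $p$.
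\end{enumerate}

\subsection{The Verlinde categories}\label{ss:ver}
A \emph{point} is a finite multiset $g$ of non-zero complex numbers. Write $|g|$
for its size and $n_g(z)$ for the multiplicity of $z$ in it. Points of size $m$
correspond to the ring homomorphisms $\ev_g:R_m\to\C$. We write $g\sqcup h$ for
the union and $gh$ for the multiset of all products. Put
\[
\zeta_k=\exp(\pi\sqrt{-1}/p^k),\qquad
[i]_k=\{\zeta_k^{i-1},\zeta_k^{i-3},\dots,\zeta_k^{1-i}\},\qquad [i]=[i]_1.
\]
Let $\bA$ be the set of sequences $a=(a_1,a_2,\dots)$ with $1\le a_k\le p$ and
$a_k=1$ for almost all $k$. Define
\[
g_a=[a_1]_1[a_2]_2[a_3]_3\cdots,\qquad
\theta_a=\pi\sum_k(a_k-1)p^{-k}<\pi .
\]
The point $g_a$ is stable under inversion. Its largest argument is $\theta_a$,
which occurs once and determines $a$. Hence a point has at most one expression as
a union of points $rg_a$ with $r>0$.

We recall the following from \cite[Theorem 1.3 and \S4]{BEO}. There are finite
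tensor categories $\Ver_{p^k}$, with union $\Ver_{p^\infty}$. Each receives a
symmetric monoidal functor from tilting modules for $\SL_2$, under which the
Frobenius--Perron dimension $\FP$ becomes the value of the character at
$\zeta_k$. The image of $T(n)$ is non-zero exactly when $n<p^k-1$. Let $L_a$ be
the tensor product over $k$ of the images of $T(a_k-1)$ in $\Ver_{p^k}$. Then
$L_a=0$ if $a_1=p$, and the $L_a$ with $a_1<p$ are the simple objects of
$\Ver_{p^\infty}$, without repetition.

For $X\in\Ver_{p^\infty}$ let $g_X$ be the union of the $g_a$ over the composition
factors $L_a$ of $X$, and put $\hgt X=|g_X|$. A semisimple $X$ is the image of a
tilting module for a product of copies of $\SL_2$. It follows that for every $X$
and every $p$-regular $\la$,
\begin{equation}\label{eq:fp}
\FP S_\la X=t_\la(g_X),\qquad\text{and}\qquad \dim X=\hgt X\ \text{ in }K.
\end{equation}

\section{Positive characters}

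\subsection{From prime ideals to characters}
If a ring homomorphism $K_\oplus(\cA)\to\R$ is non-negative on objects, then the
objects on which it vanishes form a prime ideal. The converse holds under a
growth condition.

\begin{lemma}\label{lem:exist}
Suppose that every indecomposable object of $\cA$ is a summand of a tensor power
of an object $G$. Let $I$ be a prime ideal, and let $N(T)$ be the number of
indecomposable summands of $T$ outside $I$, counted with multiplicity. If
$C>\limsup_n N(G^{\ot n})^{1/n}$, then there is a ring homomorphism
$\phi:K_\oplus(\cA)\to\R$ such that
\[
\phi(T)=0\ \ (T\in I),\qquad \phi(T)\ge1\ \ (T\notin I),\qquad \phi(G)\le C.
\]
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of additive maps $f:K_\oplus(\cA)\to\R$ which vanish on
$I$ and satisfy
\[
f(\one)=1,\qquad f(G\ot U)\le Cf(U),\qquad f(T\ot U)\ge f(U)\ge0
\]
for all objects $U$ and all $T\notin I$. It is convex, and compact for pointwise
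convergence. Since $I$ is prime, $N(T\ot U)\ge N(U)$ for $T\notin I$. So $\Omega$
contains a multiple of $U\mapsto\sum_{n\ge0}C^{-n}N(U\ot G^{\ot n})$.

For $T\notin I$, the continuous map $f\mapsto f(T\ot-)/f(T)$ preserves $\Omega$.
It has a fixed point by the Schauder--Tychonoff theorem. Thus for some $c$ the
set $\{f\in\Omega\mid f(T\ot-)=cf\}$ is non-empty. This set is again compact,
convex and preserved by all these maps. Repeat the argument for each of the
countably many objects $T\notin I$. Any element of the intersection of the
resulting decreasing sequence of sets is multiplicative.
\end{proof}

\begin{definition}
A point $g$ of size $m$ is \emph{positive} if $t_\la(g)\ge0$ for every dominant
$\la\in\Z^m$. We then write $I(g)$ for the prime ideal of modules in $\cT_m$ whose
character vanishes at $g$. A point is \emph{weakly positive} if $t_\la(g)\ge0$
for all $p$-regular partitions $\la$.
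\end{definition}

Since $e_m$ is a tilting character, it suffices to test positivity on partitions.
A positive point is stable under complex conjugation. By (T1), positive points are
closed under union, inversion and multiplication by positive scalars. The functor
$\cS\to\cS\boxtimes\cS$ with $E\mapsto E\boxtimes E$ gives, for $p$-regular $\la$,
\begin{equation}\label{eq:kron}
t_\la(gh)=\sum_{\mu,\nu}c^\la_{\mu\nu}\,t_\mu(g)\,t_\nu(h),
\end{equation}
where $\mu,\nu$ are $p$-regular and the integers $c^\la_{\mu\nu}\ge0$ do not
depend on $g,h$. Thus weakly positive points are closed under products.

\subsection{Cosets}
Let $\mu_p\subset\C^\times$ be the group of $p$th roots of unity. A \emph{coset}
means a coset of $\mu_p$. Let $g^\red$ be obtained from $g$ by removing cosets
until none is left. By (T6), $t_\la(g)=t_\la(g^\red)$ for $p$-regular $\la$.

Let $\cR_m$ be the set of dominant $\la\in\Z^m$ which do not have $p$ equal
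entries, zero entries included. The next lemma is a version for tilting characters
of a case of the wheel condition of \cite{FJMM}.

\begin{lemma}\label{lem:wheel}
The $t_\la$ with $\la\in\cR_m$ form a basis of the ideal of $\C\ot R_m$ consisting
of the functions which vanish at all points containing a coset. Consequently:
\begin{enumerate}
\item the direct sums of the $T(\la)$ with $\la\in\cR_m$ form an ideal of $\cT_m$;
\item if $|g|=m$ and $g$ contains no coset, then $t_\la(g)\ne0$ for some
$p$-regular partition $\la$ with $\ell(\la)=m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\la\in\cR_m$. After multiplying by a power of $e_m$, we may assume that $\la$
is a $p$-regular partition of length $m$. If $g$ contains a coset then
$|g^\red|<m$, so $t_\la(g)=t_\la(g^\red)=0$.

Conversely, suppose that $f\in\C\ot R_m$ has lexicographically largest exponent
$\nu$, and that $\nu_{i+1}=\dots=\nu_{i+p}=c$. Substitute the coset $u\mu_p$ for
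$x_{i+1},\dots,x_{i+p}$. By symmetry, a monomial of $f$ whose first $i$ exponents
are those of $\nu$ has all its other exponents at most $c$. So no other monomial
of $f$ can cancel the image of $x^\nu$, and the result is not zero. A non-zero
combination of the $t_\nu$ with $\nu\notin\cR_m$ is therefore outside the ideal.
This proves the first assertion, and (1) follows. So does (2), because the points
containing a coset form a Zariski closed set.
\end{proof}

The following passage from $\cS$ to $\cT_m$ has a counterpart for ideals in
\cite[\S5]{C3}.

\begin{proposition}\label{prop:extend}
Let $\phi:K_\oplus(\cS)\to\R$ be a ring homomorphism which is non-negative on
objects and vanishes on some non-zero object. There is a unique point $g$
containing no coset such that $\phi(P(\la))=t_\la(g)$ for all $p$-regular $\la$.
This point is positive, and $|g|$ and $I(g)$ depend only on the class of objects
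on which $\phi$ vanishes.

In particular, if $h$ is weakly positive then $h^\red$ is positive.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:bounded}, there is a partition $\la$ of greatest length, say
$m$, with $\phi(P(\la))>0$. By (T6) we may regard $\phi$ as defined on the image of
$K_\oplus(\cS)$ in $R_m$. Now $\la\in\cR_m$. So for any partition $\mu$ of length
at most $m$, the product $t_\la t_\mu$ is a sum of characters $t_\nu$ with $\nu$ a
$p$-regular partition, by Lemma \ref{lem:wheel}(1). The formula
\begin{equation}\label{eq:extend}
\tilde\phi(f)=\phi(t_\la f)/\phi(t_\la)
\end{equation}
therefore defines the unique extension of $\phi$ to a ring homomorphism on all
symmetric polynomials in $m$ variables, and $\tilde\phi(t_\mu)\ge0$. Since $e_m$
divides $t_\la$, we have $\tilde\phi(e_m)>0$. Thus $\tilde\phi=\ev_g$ for a
positive point $g$, which contains no coset because $t_\la(g)\ne0$.

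Any point without cosets which represents $\phi$ has size $m$ by
Lemma \ref{lem:wheel}(2), and so equals $g$. The assertion about $|g|$ and $I(g)$
follows from the definition of $m$ and from \eqref{eq:extend}.
\end{proof}

\subsection{Strings}
A \emph{string of length $i$}, where $1\le i<p$, is a set $u[i]$ with
$|\arg u|<\pi/p$. Equivalently, it is a set of $i$ elements of a coset, all of
which have strictly larger real part than the remaining elements of that coset. A
string of length $p$ is any coset $u[p]$. In both cases $u^p$ is called the
\emph{label} of the string, and the label and length determine the string.

Strings in the same coset are nested. If a point $g$ is a union of strings, they
are therefore uniquely determined, being the level sets of $n_g$ in the various
cosets. We then write $Y_i(g)$ for the multiset of labels of the strings of
length $i$. Such a point contains a coset only if $Y_p(g)$ is non-empty. For
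$r>0$ and $a\in\bA$, the point $rg_a$ is a union of strings of length $a_1$, and
\begin{equation}\label{eq:shift}
Y_{a_1}(rg_a)=r^pg_{(a_2,a_3,\dots)}.
\end{equation}

For a partition $\nu$, let $\nu^\sharp$ be obtained by repeating each part $p$
times. A coset with label $w$ satisfies $\prod_x(1+xy)=1+wy^p$. Since $L(p\nu')$
is the Frobenius twist of $L(\nu')$, comparing coefficients in (T5) gives, for
any union of cosets $g$ and any partition $\la$,
\begin{equation}\label{eq:cosets}
t_\la(g)=\begin{cases}t_\nu(Y_p(g))&\text{if }\la=\nu^\sharp,\\
0&\text{if $\la$ is not of this form.}\end{cases}
\end{equation}

\begin{lemma}\label{lem:examples}
Every union of points $rg_a$, with $r>0$ and $a\in\bA$, is positive.
\end{lemma}

\begin{proof}
It suffices to treat $g_a$. If $a_1<p$, it is weakly positive by \eqref{eq:fp} and
contains no coset, so Proposition \ref{prop:extend} applies. If $a_1=p$, use
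\eqref{eq:shift}, \eqref{eq:cosets} and induction on the number of initial entries
of $a$ which equal $p$.
\end{proof}

\section{Structure of the positive points}

In this section we prove the converse of Lemma \ref{lem:examples}. Multiplication
by the Vandermonde determinant identifies $\C\ot R_m$ with
$\bigwedge^m\C[z^{\pm1}]$. Under this identification $s_\la$ is the wedge of the
monomials $z^b$, where $b$ runs over the beads of $\la$.

\subsection{A difference operator}\label{ss:diff}
A linear functional on $\C\ot R_m$ is \emph{supported at} $g$ if it vanishes on a
power of the maximal ideal $\ker\ev_g$. Let $M$ be an $R_m$-submodule of the space
of all functionals. If $M$ contains a finite sum of functionals supported at
distinct points, then it contains each of them, by the Chinese remainder theorem.
If $M$ contains a non-zero functional supported at $g$, then it contains $\ev_g$,
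as one sees by repeatedly applying elements of the maximal ideal.

Let $\partial_x^k$ be the functional $f\mapsto((z\,d/dz)^kf)(x)$ on $\C[z^{\pm1}]$.
These functionals are linearly independent. A wedge
$\partial_{x_1}^{k_1}\wedge\dots\wedge\partial_{x_m}^{k_m}$ is supported at
$\{x_1,\dots,x_m\}$. By the confluent form of Weyl's character formula, $\ev_g$ is
a non-zero multiple of the wedge of all the $\partial_x^k$ with $0\le k<n_g(x)$.

\begin{lemma}\label{lem:strings}
Every positive point is a union of strings.
\end{lemma}

\begin{proof}
Let $g$ be positive, of size $m$. Let $M$ be the space of functionals $\psi$ for
which there is a constant $C$ with $|\psi(t_\la)|\le C\,t_\la(g)$ for all $\la$.
It contains $\ev_g$. It is an $R_m$-submodule, since a product of tilting
characters is a tilting character.

Let $1\ne\eta\in\mu_p$, and let $D$ be the derivation of the exterior algebra
induced by $f(z)\mapsto f(\eta z)$. Then $Ds_\la=(\sum_b\eta^b)s_\la$, the sum
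being over the beads of $\la$. By (T2), each $t_\la$ is an eigenvector of $D$, with
eigenvalue of modulus at most $m$. Hence $\ev_g\circ D\in M$.

The transpose of $D$ replaces one factor $\partial_x^k$ at a time by
$\partial_{\eta x}^k$. Suppose that $n_g(x)>n_g(\eta x)$, and let $g'$ be obtained
from $g$ by changing one entry $x$ to $\eta x$. Up to a non-zero scalar, the
component of $\ev_g\circ D$ supported at $g'$ is a sum of linearly independent
wedges, one for each $k$ with $n_g(\eta x)\le k<n_g(x)$. It is thus non-zero, and
so $\ev_{g'}\in M$. Applying this to the tilting characters $e_1^N$ for large $N$
gives $|e_1(g')|\le e_1(g)$. Therefore $\re(\eta x)\le\re x$.

Equality would mean $\eta x=\bar x$, which is impossible because
$n_g(\bar x)=n_g(x)$. So in every coset, each non-empty set
$\{x\mid n_g(x)\ge h\}$ with $h\ge1$ is a string.
\end{proof}

\subsection{A factorisation of characters}\label{ss:fact}
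Fix a finite family of lengths $i_c\in\{1,\dots,p\}$ with sum $m$, and let $m_i$ be
the number of indices $c$ with $i_c=i$. For arbitrary $u_c\in\C^\times$ put
\[
\gamma(u)=\bigsqcup_c u_c[i_c],\qquad Y_i=\{u_c^p\mid i_c=i\},\qquad
q_c=(-1)^{i_c-1}u_c^p .
\]
Every $x\in u_c[i_c]$ satisfies $x^p=q_c$. Let $d=(d_0,\dots,d_{p-1})$, where $d_j$
is the number of $c$ with $i_c>j$. Let $\kappa$ be the partition whose beads are
the integers $j+pk$ with $0\le j<p$ and $0\le k<d_j$. It is a $p$-core, and it is
the only partition of its size with profile $d$. So $t_\kappa=s_\kappa$ by (T2).

\begin{lemma}\label{lem:fact}
\begin{enumerate}
\item If $\la$ has profile $n$ and $s_\la(\gamma(u))\ne0$, then
$n_0+\dots+n_j\le d_0+\dots+d_j$ for all $j$.
\item If $\la$ has profile $d$, then $s_\la(\gamma(u))$ is the product of
$s_\kappa(\gamma(u))$ and a Laurent polynomial in $u$.
\item If all the $u_c[i_c]$ are strings, then $s_\kappa(\gamma(u))\ne0$.
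\end{enumerate}
\end{lemma}

\begin{proof}
Take $u$ generic at first. Let $A_c=\C[z^{\pm1}]/(z^p-q_c)$, with basis
$1,z,\dots,z^{p-1}$. Reduction followed by projection gives a map
\[
\varpi:\textstyle\bigwedge^m\C[z^{\pm1}]\longrightarrow
\bigwedge^m\bigl(\bigoplus_cA_c\bigr)\longrightarrow
\bigotimes_c\bigwedge^{i_c}A_c ,
\]
through which evaluation at $\gamma(u)$ factors. The source and target are graded
by the number of factors in each residue class, and $\varpi$ preserves this
profile. A basis vector of $\bigwedge^{i_c}A_c$ has at most $\min(i_c,j+1)$ factors
among $1,\dots,z^j$, and $\sum_c\min(i_c,j+1)=d_0+\dots+d_j$. This proves (1). It
also shows that the part of the target of profile $d$ is the line spanned by
\[
v=\textstyle\bigotimes_c(1\wedge z\wedge\dots\wedge z^{i_c-1}).
\]

If $\la$ has profile $d$, with beads $j+pk$ for $k\in B_j$, then
\[
\varpi(s_\la)=\pm\prod_{j=0}^{p-1}\det\bigl(q_c^k\bigr)_{i_c>j,\;k\in B_j}\cdot v .
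\]
For $\la=\kappa$ these are Vandermonde determinants, which divide the determinants
for any other $\la$. This proves (2). Evaluating $v$ and dividing by the
Vandermonde determinant of $\gamma(u)$, we obtain
\[
s_\kappa(\gamma(u))=\pm\prod_{c<c'}
\frac{(q_c-q_{c'})^{\min(i_c,i_{c'})}}
{\prod_{x\in u_c[i_c],\,y\in u_{c'}[i_{c'}]}(x-y)} .
\]
Each factor is a homogeneous rational function of $u_c$ and $u_{c'}$, which is
regular and non-zero where $q_c\ne q_{c'}$. If $q_c=q_{c'}$ and the two sets are
strings, then they are nested, so the numerator and denominator vanish to the same
order. This proves (3).
\end{proof}

Next we construct tilting characters whose values at $\gamma(u)$ are known. Let
$F_j$ be the operator on $\C[z^{\pm1}]$ which sends $z^b$ to $z^{b+1}$ if
$b\equiv j\pmod p$, and to zero otherwise. With $y$ an indeterminate, put
\[
A^+=(1+yF_{p-1})\cdots(1+yF_1)(1+yF_0),\qquad A^-=1+yz^{-1}.
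\]
For a character $f$ of profile $d$, let $\Theta_a^\pm f$ be the part of profile
$d$ of the coefficient of $y^{pa}$ in $(\bigwedge^mA^\pm)f$.

\begin{lemma}\label{lem:theta}
The operators $\Theta_a^\pm$ take tilting characters to tilting characters, and
\[
(\Theta_a^+f)(\gamma(u))=e_a(Y_1)\,f(\gamma(u)),\qquad
(\Theta_a^-f)(\gamma(u))=e_a(Y_p^{-1})\,f(\gamma(u)).
\]
\end{lemma}

\begin{proof}
By (T2), projection onto a profile preserves tilting characters. The coefficient
of $y^a$ in $\bigwedge^m(1+yF_j)$ is multiplication by $e_a$, followed by
projection onto the profile in which $a$ beads have passed from class $j$ to class
$j+1$. The coefficient of $y^a$ in $\bigwedge^mA^-$ is multiplication by the dual
of $e_a$. This proves the first assertion.

The operators $A^\pm$ commute with multiplication by $z^p$, so they act on each
$A_c$, compatibly with $\varpi$. The coefficient of $v$ in the image of $v$ is the
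product over $c$ of the leading principal minors of $A^\pm$ on $A_c$ of order
$i_c$. For $0\le j<p$ we have
\[
A^+z^j=z^j+yz^{j+1}+\dots+y^{p-j}z^p,\qquad A^+(1-yz)=1 .
\]
So the minor of $A^+$ is $1+y^pu_c^p$ if $i_c=1$, and is $1$ otherwise. The minor
of $A^-$ is unitriangular if $i_c<p$. If $i_c=p$, it is
$\prod_{x\in u_c[p]}(1+y/x)=1+y^pu_c^{-p}$.
\end{proof}

For a partition $\nu$ with $\ell(\nu)\le m_p$, let $\nu^\flat\in\Z^m$ be
$\nu^\sharp$ written in increasing order and preceded by zeros.

\begin{proposition}\label{prop:formula}
For all $u$ and all partitions $\nu$ of length at most $m_1$, respectively $m_p$,
\[
t_{\kappa+p\nu}(\gamma(u))=s_\kappa(\gamma(u))\,t_\nu(Y_1),\qquad
t_{\kappa-\nu^\flat}(\gamma(u))=s_\kappa(\gamma(u))\,t_\nu(Y_p^{-1}).
\]
\end{proposition}

\begin{proof}
We begin with the first formula. The $m_1$ largest beads of $\kappa$ are
consecutive multiples of $p$. The operator $\Theta_a^+$ adds $p$ vertical strips of
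size $a$ in succession, one for each residue. For $a\le m_1$, applied to a
character with highest weight $\kappa+p\mu$, where $\ell(\mu)\le m_1$, it
therefore gives one with highest weight $\kappa+p\mu+p(1^a)$: this weight arises
by moving the $a$ largest beads at every step. It follows that
$\Theta^+_{\nu'_1}\Theta^+_{\nu'_2}\cdots s_\kappa$ is the character of a tilting
module which has $T(\kappa+p\nu)$ as a summand.

By (T2) and Lemma \ref{lem:fact}(2), we have
\begin{equation}\label{eq:f}
t_{\kappa+p\nu}(\gamma(u))=s_\kappa(\gamma(u))\,f(u)
\end{equation}
for a Laurent polynomial $f$, homogeneous of degree $p|\nu|$. If all the $u_c$ are
positive real numbers, then $\gamma(u)$ is positive by Lemma \ref{lem:examples},
and $s_\kappa(\gamma(u))>0$ by Lemma \ref{lem:fact}(3). Lemma \ref{lem:theta} now
gives
\[
0\le f(u)\le e_{\nu'_1}(Y_1)\,e_{\nu'_2}(Y_1)\cdots .
\]
A Laurent polynomial which is bounded on a positive orthant is constant. Hence $f$
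involves only the variables $u_c$ with $i_c=1$.

Write $\kappa=(\sigma,\tau)$, where $\sigma$ has $m_1$ entries. Then
$\sigma_i-\sigma_{i+1}=p-1$, and $\tau$ is the core attached to the lengths
$i_c>1$. Divide $\gamma(u)$ into the part $x$ coming from $i_c=1$ and the remaining
part $x'$. Taking terms of highest degree in $x$ in \eqref{eq:f}, we find from (T3)
that
\[
t_{\sigma+p\nu}(x)\,s_\tau(x')=s_\sigma(x)\,s_\tau(x')\,f(u).
\]
By Lemma \ref{lem:fact}(3), $s_\tau(x')$ is not identically zero. So
$f=t_\nu(Y_1)$ by (T4).

For the second formula, write $\kappa=(\tau,0^{pm_p})$, where $\tau$ is now the core
attached to the lengths $i_c<p$. The tilting character
$\Theta^-_{\nu'_1}\Theta^-_{\nu'_2}\cdots s_\kappa$ has highest weight
$\kappa-\nu^\flat$. Indeed, at each step the largest possible weight is obtained
by subtracting $1$ from the last $p\nu'_k$ entries, and this does not change the
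profile. As before,
$t_{\kappa-\nu^\flat}(\gamma(u))=s_\kappa(\gamma(u))f(u)$, where $f$ now involves
only the $u_c$ with $i_c=p$. Divide $\gamma(u)$ into the part $x$ coming from
$i_c<p$ and the union of cosets $x'$. Then (T3) gives
$s_\tau(x)\,t_{\nu^\sharp}(x'^{-1})=s_\tau(x)f(u)$, and so $f=t_\nu(Y_p^{-1})$ by
\eqref{eq:cosets}.
\end{proof}

\subsection{The main theorem}

\begin{proposition}\label{prop:recursion}
If $g$ is positive, then $Y_1(g),\dots,Y_p(g)$ are positive. Their sizes and the
ideals $I(Y_i(g))$ depend only on $I(g)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:strings} we may write $g=\gamma(u)$, with all the $u_c[i_c]$
strings. Then $s_\kappa(g)>0$. Suppose that $I(g)=I(h)$. Then $s_\kappa(h)\ne0$, so
by Lemma \ref{lem:fact}(1) the partial sums of the vector $d$ for $g$ are at most
those for $h$. By symmetry the two vectors are equal. Hence $I(g)$ determines the
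sizes $m_i$. The assertions for $i=1$ and $i=p$ now follow from
Proposition \ref{prop:formula}.

Let $1<i<p$ and $1\le j<p$. The product $[i][j]$ is the union of the $[k]$ with
$k=|i-j|+1,|i-j|+3,\dots,i+j-1$. Here $[p]$ is a coset, and $[p+s]\sqcup[p-s]$ is
a union of two cosets for $0<s<p$. Removing these leaves the $[k]$ with
\[
|i-j|+1\le k\le\min(i+j-1,\;2p-1-i-j),\qquad k\equiv i+j-1\pmod 2 .
\]
All these $k$ are less than $p$, and $k=1$ occurs exactly when $i=j$. Therefore
\[
Y_i(g)=Y_1\bigl((g[i])^\red\bigr).
\]
By \eqref{eq:kron}, the point $g[i]$ is weakly positive, and $I(g)$ determines the
$p$-regular $\la$ with $t_\la(g[i])=0$. By Proposition \ref{prop:extend},
$(g[i])^\red$ is positive, and its size and ideal depend only on $I(g)$. The
result follows from the case of $Y_1$.
\end{proof}

\begin{theorem}\label{thm:positive}
A point is positive if and only if it has the form
\[
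r_1g_{a^1}\sqcup\dots\sqcup r_sg_{a^s},\qquad r_j>0,\quad a^j\in\bA .
\]
Two positive points of the same size define the same ideal if and only if they
have the same multiset $\{a^1,\dots,a^s\}$.
\end{theorem}

\begin{proof}
Points of this form are positive by Lemma \ref{lem:examples}. Conversely let $g$
be positive, and use induction on $|g|$. By \eqref{eq:shift}, $g$ has the stated
form if all the $Y_i(g)$ do. If $g$ has a string of length greater than $1$, then
all the $Y_i(g)$ are smaller than $g$, and Proposition \ref{prop:recursion}
completes the argument.

Otherwise every $x\in g$ has $|\arg x|<\pi/p$, and $Y_1(g)$ is the positive point
formed by the $p$th powers of the entries of $g$. Repeat the operation $Y_1$. If a
longer string ever appears, we are in the previous case. If not, then
$|\arg x|<\pi/p^k$ for all $k$ and all $x\in g$. Then $g$ consists of positive real
numbers, and has the stated form with each $a^j=(1,1,\dots)$.

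Restrict $T\in\cT_m$ to the Levi subgroup with blocks of sizes $|g_{a^j}|$. By
(T1), the value of $\ch T$ at $\bigsqcup_jr_jg_{a^j}$ is a Laurent polynomial in
the $r_j$ with non-negative coefficients. So its vanishing does not depend on the
$r_j$. In the other direction, let $k$ be so large that all the $a^j$ have only
ones after the $k$th place. By \eqref{eq:shift}, the multiplicity of
$(a_1,\dots,a_k,1,1,\dots)$ among them is the size of $Y_{a_k}\cdots Y_{a_1}(g)$.
By Proposition \ref{prop:recursion} this depends only on $I(g)$.
\end{proof}

\section{Structure of the ideals: the general linear and symmetric cases}

\begin{theorem}\label{thm:gl}
For all $m$ and $p$, the map $g\mapsto I(g)$ is a bijection from the set of points
$g=g_{a^1}\sqcup\dots\sqcup g_{a^s}$ of size $m$ onto the set of prime ideals of
$\cT_m$. A tilting module $T$ lies in the ideal generated by $T'$ if and only if
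$\ch T$ vanishes at each of these points at which $\ch T'$ vanishes.
\end{theorem}

\begin{proof}
The number of summands of a module is at most its dimension. By (T1) and
Lemma \ref{lem:exist}, every prime ideal is therefore $I(g)$ for a positive point
$g$. Now apply Theorem \ref{thm:positive}, and recall that every ideal is an
intersection of primes.
\end{proof}

\begin{theorem}\label{thm:sym}
The map $X\mapsto I_X$ is a bijection from the set of isomorphism classes of
semisimple objects of $\Ver_{p^\infty}$ onto the set of non-zero prime ideals of
$\cS$.
\end{theorem}

\begin{proof}
By \eqref{eq:fp}, $I_X$ is the non-zero prime ideal on which evaluation at $g_X$
vanishes. It determines $|g_X|$ and $I(g_X)$ by Proposition \ref{prop:extend}, and
so determines $X$ by Theorem \ref{thm:positive}.

Let $I$ be a non-zero prime ideal. By Lemma \ref{lem:bounded}, the partitions $\la$
with $P(\la)\notin I$ have length at most some $m$. By (T6), $E^{\ot n}$ has at most
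$m^n$ summands outside $I$. Lemma \ref{lem:exist} and Proposition \ref{prop:extend}
show that $I$ is defined by a positive point without cosets. By
Theorem \ref{thm:positive} this point is $\bigsqcup_jr_jg_{a^j}$, with each
$a^j_1<p$, and we may replace the $r_j$ by $1$. Thus $I=I_X$ for
$X=\bigoplus_jL_{a^j}$.
\end{proof}

By \cite[\S2.1]{C3}, the prime ideals of $\cS$ which do not contain $E$ correspond
to the T-indecomposable inductive systems: an ideal $I$ corresponds to the system
of simple modules $D^\la$ with $P(\la)\notin I$. So Coulembier's conjecture holds.

\begin{corollary}
Apart from the system of all simple modules, the T-indecomposable inductive
systems of the symmetric groups over $K$ are the systems
$\{D^\la\mid S_\la X\neq0\}$, where $X$ is a non-zero semisimple object of
$\Ver_{p^\infty}$. The system determines $X$ up to isomorphism.
\end{corollary}

\section{Tensor categories of moderate growth}

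\subsection{The Verlinde class of an object}
Let $I$ be a prime ideal in a category $\cA$. For $U\in\cA$, the class
$I_U=\{P\in\cS\mid P(U)\in I\}$ is a prime ideal of $\cS$. Call $U$ \emph{bounded}
if $I_U\ne0$. In that case Theorem \ref{thm:sym} provides a unique semisimple
$X\in\Ver_{p^\infty}$ with $I_U=I_X$, and we put
\[
\mathrm v(U)=[X]\in\Gr(\Ver_{p^\infty}).
\]
Note that $\mathrm v(U)=0$ if and only if $U\in I$.

\begin{lemma}\label{lem:v}
The bounded objects are closed under direct sums, summands and tensor products.
The map $\mathrm v$ is additive and multiplicative on them. If $\mathrm v(U)=[X]$,
then $\mathrm v(S_\la U)=[S_\la X]$.
\end{lemma}

\begin{proof}
Suppose that $I_U=I_X$ and $I_{U'}=I_{X'}$. Decompose the image of $P\in\cS$ under
$E\mapsto E\boxtimes E$ into objects $P_1\boxtimes P_2$. Since $I$ is prime,
$P\in I_{U\ot U'}$ if and only if each of these has $P_1\in I_U$ or
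$P_2\in I_{U'}$. Hence $I_{U\ot U'}=I_{X\ot X'}$. In the same way
$I_{U\oplus U'}=I_{X\oplus X'}$ and $I_{S_\la U}=I_{S_\la X}$. These ideals are
non-zero and depend only on the composition factors of the objects on the right.
Finally, $I_{U\oplus U'}\subseteq I_U$ for any $U$ and $U'$.
\end{proof}

\subsection{The main theorem}
A tensor category $\cC$ has \emph{moderate growth} if the \emph{growth dimension}
\[
\gd(U)=\lim_{n\to\infty}\len(U^{\ot n})^{1/n}
\]
of each of its objects is finite \cite{CEO1}. The limit exists because the lengths
are supermultiplicative.

\begin{theorem}\label{thm:growth}
Let $\cC$ be a symmetric tensor category of moderate growth over $K$.
\begin{enumerate}
\item For every $U\in\cC$ there is a unique semisimple $X\in\Ver_{p^\infty}$ such
that $S_\la U=0$ exactly when $S_\la X=0$. The assignment $U\mapsto[X]$ defines a
ring homomorphism $\mathrm v:\Gr(\cC)\to\Gr(\Ver_{p^\infty})$. It is compatible
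with exact symmetric tensor functors, and any such functor
$\cC\to\Ver_{p^\infty}$ induces it.
\item We have $\gd(U)=\FP\mathrm v(U)$ for all $U$. In particular $\gd$ defines a
ring homomorphism $\Gr(\cC)\to\bigcup_k\Z[2\cos(\pi/p^k)]$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Since $\dim\End(U^{\ot n})\le\len(U^{\ot n})^2$, the action of $K\Sym_n$ on
$U^{\ot n}$ is not faithful for large $n$. By Lemma \ref{lem:bounded}, $U$ is
bounded with respect to the zero ideal. The ideal $I_U$ depends only on the
composition factors of $U$, and is unchanged by exact tensor functors, as these
are faithful. So (1) follows from Lemma \ref{lem:v}.

(2) A non-zero object of $\Ver_{p^\infty}$ has $\FP\ge1$. Hence
$\len(U^{\ot n})\le(\FP X)^n$, which gives $\gd(U)\le\FP X$.

For the reverse inequality let $C>\gd(U)$, and write $X=\bigoplus_jL_j$ with each
$L_j$ simple. The number of summands of $E^{\ot n}$ outside $I_U$ is at most
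$\len(U^{\ot n})$. Lemma \ref{lem:exist} and the proof of Theorem \ref{thm:sym}
therefore give a point $g=\bigsqcup_jr_jg_{L_j}$ such that
\[
\sum_jr_j\FP L_j=e_1(g)\le C,
\]
and such that every non-zero value $t_\la(g)$, with $\la$ a $p$-regular partition,
is at least $1$.

For $Z\in\Ver_{p^\infty}$ put $h=\bigsqcup_jr_jg_{L_j\ot Z}$. By \eqref{eq:fp} and
\eqref{eq:kron}, $t_\la(h)=t_\la(gg_Z)$ for $p$-regular $\la$, and the non-zero
values among these are again at least $1$. As $h$ contains no coset,
Lemma \ref{lem:wheel}(2) gives such a $\la$ of length $m=|h|$ with $t_\la(h)\ne0$.
The partitions $\la+(N^m)$ are also $p$-regular, so $t_\la(h)e_m(h)^N\ge1$ for all
$N\ge0$. Thus $e_m(h)\ge1$, that is,
\[
\sum_j\hgt(L_j\ot Z)\log r_j\ge0 .
\]

Choose $k$ with $X\in\Ver_{p^k}$. The regular element of $\R\ot\Gr(\Ver_{p^k})$ is
a positive combination of classes of objects, on which each $[L_j]$ acts as the
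scalar $\FP L_j$ \cite[\S6.1]{EGNO}. Substituting it for $Z$, we obtain
$\sum_j\FP(L_j)\log r_j\ge0$. Since $r\ge1+\log r$, it follows that
$C\ge\sum_j\FP L_j=\FP X$.
\end{proof}

\section{Structure of the ideals: the Brauer case}

To classify the primes of $\cB(\delta)$, we must show that the Verlinde class of
the generator has the right dimension and carries a form. In the next three lemmas
$\cA$ is a rigid category, $I$ is a prime ideal, $U$ is a bounded object, and $X$
is the semisimple object with $\mathrm v(U)=[X]$. Put $g=g_X$ and $m=\hgt X$.

\subsection{The dimension}
The following is a form of a result of Coulembier \cite[\S5]{C3}. We include a
short proof.

\begin{lemma}\label{lem:dim}
We have $\dim U=\dim X$ in $K$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the core attached to $g$ in \S\ref{ss:fact}. Since $g$ contains no
coset, $d_{p-1}=0$, and so $\la=\kappa+(1^m)$ is also a $p$-core. By
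Lemma \ref{lem:fact}(3), $S_\la U\notin I$. Let $c(b)$ denote the content of a box
$b$. Adding to $\la$ all its addable boxes with $c(b)\equiv-m\pmod p$ gives a
$p$-core $\mu$ of length $m+1$. Thus $S_\mu U\in I$.

The Specht modules of $\la$ and $\mu$ are projective over the $p$-adic integers
$\Z_p$. Choose corresponding primitive idempotents with
$\epsilon_\mu\le\epsilon_\la\ot1$. Close up the last $|\mu|-|\la|$ strands of
$\epsilon_\mu$, giving each loop the indeterminate value $t$. The result lies in
$\epsilon_\la\Z_p[t]\Sym_{|\la|}\epsilon_\la=\Z_p[t]\epsilon_\la$. On closing the
remaining strands and using the hook content formula, we see that it equals
\[
\frac{H_\la}{H_\mu}\prod_{b\in\mu/\la}(t+c(b))\cdot\epsilon_\la ,
\]
where the hook products $H_\la$ and $H_\mu$ are prime to $p$. Now reduce modulo $p$
and put $t=\dim U$. If $\dim U\ne m$ in $K$, then the identity of $S_\la U$ factors
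through the product of $S_\mu U$ and a tensor power of $U^*$. This contradicts
$S_\la U\notin I$.
\end{proof}

\subsection{The form}

\begin{lemma}\label{lem:even}
If $p$ is odd and $U$ has a skew form, then $m$ is even.
\end{lemma}

\begin{proof}
Suppose that $m$ is odd. Put $2n=m+p$ and $h=g\sqcup\mu_p$. The point $h$ is stable
under inversion and does not contain $-1$. So $n_h(1)=2c$ is even, and $h$ is the
spectrum of an element of $\Sp_{2n}(\C)$. Since $g$ contains no coset, there is
$\eta\in\mu_p$ with $n_h(\eta)=1$. Necessarily $\eta\ne1$.

Let $J$ be the span, in the complex character ring of $\Sp_{2n}$, of the characters
of all indecomposable summands of the restrictions of the $\GL_{2n}$-modules
$T(\la)$ with $\la\in\cR_{2n}$. Restriction of characters is surjective, so $J$ is
an ideal by Lemma \ref{lem:wheel}(1). We claim that $J$ vanishes at $h$.

By Lemma \ref{lem:dim} we have $\dim U=2n$ in $K$. Hence the functors $F_U$ and
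$F=F_{K^{2n}}$ are both defined on $\cB(-2n)$. For every $T\in\cB(-2n)$,
\[
\FP\mathrm v(F_UT)=(\ch FT)(h).
\]
Indeed, both sides equal $t_\la(g)$ for $T=S_\la V$, and these objects span
$K_\oplus(\cB(-2n))$ by Lemma \ref{lem:brauer}(1) below. In the definition of $J$
we may twist by the determinant, and so take $\la$ to be a $p$-regular partition
of length $2n>m$. Then $S_\la U\in I$. As $F$ is full, each summand of
$F(S_\la V)$ is $FT$ for a summand $T$ of $S_\la V$, and $F_UT\in I$. This proves
the claim.

Weyl's formula identifies the character ring with $\bigwedge^nO$, where $O$ is the
space of Laurent polynomials with $f(z^{-1})=-f(z)$. The remarks on supports in
\S\ref{ss:diff} apply here too. The functional $\ev_h$ is a non-zero multiple of
the wedge of
\[
\partial_1^1,\ \partial_1^3,\ \dots,\ \partial_1^{2c-1}
\qquad\text{and}\qquad \partial_x^k\quad(0\le k<n_h(x)),
\]
where one $x$ is taken from each pair $\{x,x^{-1}\}$ with $x\ne1$. Let $D$ be the
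derivation induced by $f(z)\mapsto f(\eta z)+f(\eta^{-1}z)$. By the linkage
principle \cite[II.6]{J}, the character of an indecomposable module is an
eigenvector of $D$. Hence $DJ\subseteq J$.

The transpose of $D$ moves one factor of a wedge at a time, and for odd $k$ it
sends $\partial_1^k$ to $2\partial_\eta^k$. Let $h_s$ be obtained from $h$ by
replacing $s$ pairs $\{1,1\}$ by $\{\eta,\eta^{-1}\}$. Starting from $\ev_h$,
compose with $D$ and take the component supported at $h_s$, successively for
$s=1,\dots,c$. All the resulting functionals annihilate $J$. The last one is
obtained from $2^cc!\,\ev_h$ by changing each $\partial_1^k$ to $\partial_\eta^k$.
It is not zero, because the only factor at $\eta^{\pm1}$ originally present had
order $0$. Therefore $J$ vanishes at $h_c$.

But $h_c$ does not contain $1$, and it agrees with $g$ outside $\mu_p$. So it
contains no coset, contrary to Lemma \ref{lem:wheel}(2).
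\end{proof}

Call $a\in\bA$ \emph{even} or \emph{odd} according to the parity of
$\sum_k(a_k-1)$. By its construction, $L_a$ has a symmetric form if $a$ is even,
and a skew form if $a$ is odd.

\begin{lemma}\label{lem:form}
If $U$ has a skew form, then so has $X$. If moreover $p$ is odd, then every $L_a$
with $a$ even has even multiplicity in $X$.
\end{lemma}

\begin{proof}
For $p=2$, symmetric and skew forms are the same, and there is nothing to prove.
For odd $p$ it suffices to prove the second assertion. The entries of $g_a$ have
odd order if $a$ is even, and even order if $a$ is odd. Suppose that the assertion
fails, and choose an even $a$ of odd multiplicity with $\theta_a$ maximal. For a
root of unity $x$ of odd order, $n_g(x)$ is then odd if $\arg x=\theta_a$, and even
if $|\arg x|>\theta_a$.

Let $\eta_0=\zeta_1^{p-1}$, which is an element of $\mu_p$ of least real part.
Since $a_1<p$ we have $\theta_a<\arg\eta_0$, and there is an even $b\in\bA$ with
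$\theta_a+\theta_b=\arg\eta_0$. In the sum
\[
n_{gg_b}(\eta_0)=\sum_{y\in g_b}n_g(\eta_0/y),
\]
the elements $\eta_0/y$ have odd order and have arguments in
$[\theta_a,\,2\pi-2\pi/p-\theta_a]$. Exactly one has argument $\theta_a$. So the
sum is odd. On the other hand, inversion pairs off the terms of the corresponding
sum for $n_{gg_b}(1)$ with $y\ne1$. Hence
$n_{gg_b}(1)\equiv n_g(1)n_{g_b}(1)\pmod 2$, and this is even because
$n_g(1)\equiv m\equiv0$ by Lemma \ref{lem:even}.

Put $h=(gg_b)^\red$. By Proposition \ref{prop:extend}, $h=g_{X\ot L_b}$; this is
empty if $b_1=p$. As $h$ is a union of strings of length less than $p$, it does not
contain $\eta_0$. Therefore
\[
|h|\equiv n_h(1)=n_{gg_b}(1)-n_{gg_b}(\eta_0)\equiv1\pmod2 .
\]
Now consider $\cA\boxtimes\Ver_{p^\infty}$, with the prime ideal generated by $I$.
The object $U\boxtimes L_b$ has a skew form, and its Verlinde class is
$[X\ot L_b]$ by Lemma \ref{lem:v}. So $|h|$ is even by Lemma \ref{lem:even}, which
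is a contradiction.
\end{proof}

\subsection{The main theorem}
The next lemma is independent of the preceding three.

\begin{lemma}\label{lem:brauer}
\begin{enumerate}
\item The objects $S_\la V$ span $K_\oplus(\cB(\delta))$.
\item A non-zero ideal $J$ of $\cB(\delta)$ contains $S_\la V$ whenever $\ell(\la)$
is sufficiently large.
\end{enumerate}
\end{lemma}

\begin{proof}
The quotient of $\End(V^{\ot r})$ by the morphisms which factor through sums of
smaller tensor powers is $K\Sym_r$. So the indecomposable objects which first
occur in $V^{\ot r}$ are labelled by the $p$-regular partitions $\la$ of $r$. Call
them $Q(\la)$. Then $S_\la V$ is the direct sum of $Q(\la)$ and objects which occur
in smaller powers. This proves (1).

The same description shows that $Q(\mu)$ is a summand of $Q(\la)\ot V^{\ot s}$
whenever $P(\mu)$ is a summand of $P(\la)\ot E^{\ot s}$. By
Lemma \ref{lem:bounded}, there is $N$ such that $Q(\mu)\in J$ for $\ell(\mu)>N$.
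Choose a vector space $W$ with a skew form, of dimension $-\delta$ modulo $p$,
which has a totally isotropic subspace $W_0$ of dimension $N$. (If $p=2$ and
$\delta=1$, take the orthogonal sum of a symplectic space and a line.) Diagrams
with a cap annihilate $W_0^{\ot r}$. Hence $F_WQ(\mu)$ contains $S_\mu W_0$, which
is non-zero if $\ell(\mu)\le N$. So $J$ contains every object annihilated by
$F_W$, and in particular $S_\la V$ for $\ell(\la)>\dim W$.
\end{proof}

\begin{theorem}\label{thm:brauer}
Let $\delta\in\F_p$.
\begin{enumerate}
\item The map $X\mapsto\{T\in\cB(\delta)\mid F_XT=0\}$ is a bijection from the set
of isomorphism classes of semisimple objects $X\in\Ver_{p^\infty}$ which have
dimension $-\delta$ and admit a skew form, onto the set of non-zero prime ideals
of $\cB(\delta)$. The ideal does not depend on the choice of form.
\item Every non-zero proper ideal of $\cB(\delta)$ is an intersection of finitely
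many of these primes.
\end{enumerate}
\end{theorem}

Explicitly, $X=\bigoplus_aL_a^{\oplus n_a}$ is subject to
$\sum_an_a\prod_ka_k\equiv-\delta\pmod p$ and, if $p$ is odd, to the condition that
$n_a$ be even for even $a$. For odd $p$, tensoring with the odd line
$L_{(p-1,1,1,\dots)}$ gives the equivalent statement with symmetric forms and
dimension $\delta$.

\begin{proof}
(1) The kernel of $F_X$ is prime. Its inverse image in $\cS$ is $I_X$, so it is
non-zero and determines $X$.

Conversely, let $I$ be a non-zero prime. By Lemmas \ref{lem:brauer}(2) and
\ref{lem:v}, every object is bounded with respect to $I$. Let $\mathrm v(V)=[X]$
with $X$ semisimple. By Lemmas \ref{lem:dim} and \ref{lem:form}, $X$ has dimension
$-\delta$ and admits a skew form. Choose any such form. The equality
$\mathrm v(T)=[F_XT]$ holds for $T=S_\la V$ by Lemma \ref{lem:v}, and hence for all
$T$ by Lemma \ref{lem:brauer}(1). Thus $T\in I$ if and only if $F_XT=0$.

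(2) A non-zero proper ideal $J$ is the intersection of the primes containing it.
By Lemma \ref{lem:brauer}(2), $\hgt X$ is bounded for the corresponding objects
$X$. Each such $X$ is the image of a tilting module $Z$ for a group $\SL_2^s$, the
$j$th factor being sent to $\Ver_{p^{l_j}}$. Here $Z$ is a direct sum of external
tensor products of modules $T(i)$ with $i<p$, it has a skew form, and
$s\le\dim Z=\hgt X$. So finitely many modules $Z$ suffice.

Fix $Z$. For $l\in\{1,2,\dots,\infty\}^s$, let $I(Z,l)$ consist of the $T$ such that
$\ch F_ZT$ vanishes at $(\zeta_{l_1},\dots,\zeta_{l_s})$, where $\zeta_\infty=1$.
This is a prime ideal, and it is the kernel of $F_X$ when $Z$ and $l$ come from $X$.
By \S\ref{ss:ver}, $T$ belongs to it if and only if every indecomposable summand
$T(n_1)\boxtimes\dots\boxtimes T(n_s)$ of $F_ZT$ has $n_j\ge p^{l_j}-1$ for some
$j$. Hence $I(Z,l)$ decreases as $l$ increases, and it is the intersection of the
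$I(Z,l')$ with $l'\le l$ finite.

The finite vectors $l'$ with $J\subseteq I(Z,l')$ thus form a downward closed set.
By Dickson's lemma, this set is a finite union of sets $\{l'\mid l'\le l\}$ with
$l\in\{1,2,\dots,\infty\}^s$. The finitely many primes $I(Z,l)$ obtained in this
way, as $Z$ varies, have intersection $J$.
\end{proof}

The oriented Brauer category $\mathcal{OB}(\delta)$ is the free rigid category on
an object $V$ of dimension $\delta$.

\begin{theorem}\label{thm:ob}
The non-zero prime ideals of $\mathcal{OB}(\delta)$ are, without repetition, the
kernels of the functors $V\mapsto X$, where $X$ runs over the semisimple objects of
$\Ver_{p^\infty}$ of dimension $\delta$.
\end{theorem}

\begin{proof}
Let $I$ be a non-zero prime. Bending strands converts the identity of a non-zero
indecomposable object of $I$ into a non-zero element of some $K\Sym_r$, which
factors through an object of $I$. So $V$ is bounded by Lemma \ref{lem:bounded}.
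Since $S_\la(V^*)\cong(S_\la V)^*$, we have $\mathrm v(V^*)=\mathrm v(V)$. As in
Lemma \ref{lem:brauer}(1), the objects $S_\la V\ot S_\mu V^*$ span the split
Grothendieck ring. Semisimple objects of $\Ver_{p^\infty}$ are self-dual, so the
proof of Theorem \ref{thm:brauer}(1) now applies, with no form required.
\end{proof}

\subsection{Further comments}
These theorems describe which direct summands of tensor powers can vanish together.
They do not classify ideals of morphisms, which can be much more numerous than
thick ideals, as is seen already for quantum groups of rank two \cite{CEO2}.
Similarly, Theorem \ref{thm:growth} produces a homomorphism of Grothendieck rings
and not a functor, so it does not settle the conjecture of \cite{BEO}. It does show
that a counterexample could not be detected by the vanishing of the objects
$S_\la U$, or by growth dimensions.

\end{document}
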